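\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\out}{\mathit{out}}
\newcommand{\pre}{\mathit{pre}}
\newcommand{\roots}{\mathit{roots}}
\newcommand{\anc}{\mathit{in}}

\begin{document}
\title{\bf Strong Connectivity in Directed Graphs\\ under Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the strongly connected components of a directed graph (digraph) $G$ with $n$ vertices after the failure of a set $F$ of at most $k$ vertices and edges, where $k$ is any fixed integer. First, we give deterministic data structures of size $n\log^{O(k)}n$ that answer the following queries in $\log^{O(k)}n$ time:
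\begin{itemize}
\item Is a query vertex reachable from a fixed source in $G\setminus F$?
\item Are two query vertices strongly connected in $G\setminus F$?
\end{itemize}
Second, in space $n\operatorname{polylog}n$ and query time $\operatorname{polylog}n$, we compute:
\begin{itemize}
\item The number of strongly connected components of $G\setminus F$.
\item The largest and the smallest size of these components, and any fixed additive function of their sizes.
\end{itemize}
Near-linear space with polylogarithmic query time was known for the first query only when $k\le2$, and for the others only when $k=1$. We also show that the constant query time available for one failure cannot be kept: for $k\geq2$, counting the components in space $n\operatorname{polylog}n$ takes $\Omega(\log n/\log\log n)$ time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G=(V,E)$ be a simple digraph with $n$ vertices and $m$ edges. Vertices $x$ and $y$ are \emph{strongly connected} if each reaches the other, and the classes of this relation are the \emph{strongly connected components} (SCCs) of $G$. For a set $F$ of \emph{failed} vertices and edges, $G\setminus F$ is the digraph that remains when $F$ is deleted. Our aim is to preprocess $G$ so that questions about the SCCs of $G\setminus F$ can be answered quickly for every $F$ with $|F|\le k$.

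The case $k=1$ was settled by Georgiadis, Italiano and Parotsidis~\cite{GIP}. Their $O(n)$-space structure tests in constant time whether a failure separates two given vertices. Within the same bounds it returns the number of SCCs, their largest and smallest size, and sums over their sizes. It is built from dominator trees and loop nesting trees, which describe the effect of one deletion only. For larger $k$ there are two obvious solutions. One can recompute the SCCs at each query, in $O(m+n)$ time, or one can tabulate all answers, in space $n^{\Omega(k)}$. For every $k\geq2$, the known improvements for pairwise or counting queries still lose a polynomial factor in space or in time.

\paragraph{Our results.}
Throughout, $k$ is fixed and $O(\cdot)$ hides factors that depend on $k$. In \emph{exponents}, however, $O(\cdot)$ hides only absolute constants. We write $\Ot(\cdot)$ to hide a power of $\log n$ whose exponent depends on $k$. All our structures are deterministic, are built in $O(n^{O(1)})$ time, and allow vertex and edge failures in the same query. With $O(n\log^{O(k)}n)$ space and $O(\log^{O(k)}n)$ query time we can:
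\begin{itemize}
\item Test whether a fixed source reaches a query vertex in $G\setminus F$ (Theorem~\ref{thm:ssr}).
\item Test whether two query vertices are strongly connected in $G\setminus F$ (Theorem~\ref{thm:pair}).
\end{itemize}
With $\Ot(n)$ space and $\Ot(1)$ query time we can (Theorem~\ref{thm:count}):
\begin{itemize}
\item Count the SCCs of $G\setminus F$, or those whose size lies in a query interval.
\item Find the largest and the smallest size of an SCC of $G\setminus F$.
\item Evaluate $\sum_X g(|X|)$ over the SCCs $X$ of $G\setminus F$, for a function $g$ fixed in advance. For example, $g(x)=\binom x2$ gives the number of strongly connected pairs.
\end{itemize}
Thus the constant-time strong connectivity and counting queries of \cite{GIP} extend to every fixed number of failures at a polylogarithmic cost. For counting, such a cost is unavoidable as soon as $k=2$ (Theorem~\ref{thm:lower}).

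\paragraph{Related work.}
For pairwise queries under two vertex failures, Georgiadis, Kosinas and Tsokaktsis~\cite{GKT} obtained $O(n\sqrt m)$ space and $O(\sqrt m)$ time. We reduce these bounds to $O(n\log n)$ and $O(\log n)$ (Corollary~\ref{cor:two}). For general $k$, the Monte Carlo reachability oracle of van den Brand and Saranurak~\cite{vdBS} has constant query time but uses $\Ot(n^2)$ space. The structure of Baswana, Choudhary and Roditty~\cite{BCR19} and the $O(n\log n)$-edge preservers of Hoppenworth, Saranurak and Wang~\cite{HSW} give near-linear query time.

For single-source reachability, Choudhary~\cite{Choudhary} achieved $O(n)$ space and $O(1)$ time when $k=2$. For $k\geq3$, the only near-linear-space solution we know of is to search the sparse subgraph of~\cite{BCR18}, in $O(n)$ time.

The closest results are two recent oracles, both randomized and based on flow augmentation~\cite{KKPW}. Ahi et al.~\cite{Ahi} test reachability between \emph{one fixed pair} of vertices under $k$ edge failures, in $O(n\log n)$ space and $O(\log n)$ time. Anand, Saranurak and Wang~\cite{ASW} test whether the \emph{whole} of $G\setminus F$ is strongly connected under $k$ edge failures, in $n^{1+o(1)}$ space and $n^{o(1)}$ time. The latter query reduces to $k$ pairwise queries, so we replace both $n^{o(1)}$ factors by $\log^{O(k)}n$ and remove the randomization (Corollary~\ref{cor:global}). The dependence on $k$ in~\cite{ASW} is $2^{\operatorname{poly}(k)}$. Ours is larger, and we have not tried to optimize it.

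\paragraph{Key ideas.}
The main work is the single-source oracle, which we build by induction on the number of failures. For the induction to close, the source is replaced by a set of sources that comes from a restricted family and is accessible only through membership tests. The inductive step has two halves. The first decides reachability for the \emph{anchors} of the failed vertices, a polylogarithmic number of vertices chosen in advance for each possible failure. The second uses anchors to learn the status of most of a tree path through a failure. It then deletes a precomputed part of that path, which contains the failure and whose status is fully known. What remains is an instance with fewer failures. Once $F$ has been processed, a vertex is classified by $O(1)$ searches in small tables, and so counting reduces to orthogonal range searching.

Several tools come from earlier work. Our representative lists are a direct consequence of~\cite{BCR18}. Heavy paths of a depth-first search tree were used for SCCs under failures in~\cite{BCR19}. The hierarchy of unbreakable terminal sets, and the distinction between one giant component and the others, are taken from~\cite{HSW}, which builds on~\cite{LPS}. Placing single-source oracles on the nodes of a decomposition is the approach of~\cite{GKT}. Lemma~\ref{lem:regions} is a derandomized analogue of Cohen's least-element lists~\cite{Cohen}. The final count uses cancellation, as in~\cite{GIP}.

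\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:ssr} constructs the single-source oracle. Section~\ref{sec:pair} treats pairwise queries, and Section~\ref{sec:count} treats counting and its lower bound. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}
\label{sec:prelim}

We use a word RAM with $\Theta(\log n)$-bit words and measure space in words. ``Polynomial time'' means a polynomial of absolute degree, times a factor depending on $k$. We write $R_G(A,F)$ for the set of vertices reachable from $A\setminus F$ in $G\setminus F$. We write $N^+(L)$ for the set of vertices outside $L$ that have an in-neighbor in $L$.

For a rooted tree $T$, the set of descendants of $v$, including $v$, is $T(v)$. The heavy path decomposition~\cite{ST} partitions $T$ into downward paths, such that the path from the root to any vertex meets $O(\log n)$ of them.

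\begin{lemma}[Path Lemma \cite{Tarjan}]
\label{lem:path}
Let $\pre$ be the preorder of a depth-first search (dfs) tree of a digraph. If $\pre(x)<\pre(y)$, then every path from $x$ to $y$ contains a common ancestor of $x$ and $y$. In particular, if $(x,y)$ is an edge, then $x$ is an ancestor of $y$.
\end{lemma}

\subsection{Representative lists}

\begin{theorem}[\cite{BCR18}]
\label{thm:bcr}
Given a digraph $\Gamma$, a vertex $\sigma$ and an integer $\kappa$, one can compute in $2^\kappa|V(\Gamma)|^{O(1)}$ time a spanning subgraph $\Gamma'$ with all in-degrees at most $2^\kappa$, such that $R_{\Gamma'}(\sigma,\Phi)=R_\Gamma(\sigma,\Phi)$ for every set $\Phi$ of at most $\kappa$ vertices and edges.
\end{theorem}

(Mixed failures reduce to edge failures by splitting each vertex into an edge.)

\begin{lemma}
\label{lem:rep}
Let $\Gamma$ be a digraph with a vertex $\sigma$, let $W\subseteq V(\Gamma)$, and let $\kappa,r=O(1)$. One can compute in polynomial time a set $W'\subseteq W$ of size at most $2^{\kappa+r}$ with the following property. For all $\Phi$ and $Z$ with $|\Phi|\le\kappa$ and $|Z|\le r$, if $R_\Gamma(\sigma,\Phi)$ meets $W\setminus Z$, then it meets $W'\setminus Z$.
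\end{lemma}
\begin{proof}
Add a sink $\tau$ and, for each $w\in W$, a new vertex $w'$ with edges $(w,w')$ and $(w',\tau)$. Apply Theorem~\ref{thm:bcr} with parameter $\kappa+r$, and let $W'$ consist of those $w$ for which $(w',\tau)$ is kept. Now delete $\Phi$ and the vertices $z'$, $z\in Z\cap W$. If $\tau$ is still reachable, then it is reachable through a kept edge.
\end{proof}

\subsection{Important separators and terminal sets}

A \emph{$t$--$Y$ separator} is a vertex set $Z$, disjoint from $Y\cup\{t\}$, such that $R_G(t,Z)\cap Y=\emptyset$. It is \emph{important} if it is inclusion-minimal and no separator $Z'$ with $|Z'|\le|Z|$ has $R_G(t,Z')\supsetneq R_G(t,Z)$. Every separator $Z$ is \emph{dominated} by an important separator $Z^*$, in the sense that $|Z^*|\le|Z|$ and $R_G(t,Z)\subseteq R_G(t,Z^*)$. There are at most $4^\kappa$ important separators of size at most $\kappa$, and they can be listed in $4^\kappa n^{O(1)}$ time~\cite{CCHM}.

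Fix $q=k2^k+k$. Terminal sets of the following kind appear in~\cite{HSW}. We give a proof because we need $q$ to be independent of $n$ in a polynomial-time construction. Its second half is the standard shadow argument of~\cite{MR,CCHM}.

\begin{lemma}
\label{lem:terminals}
In any digraph $G=(V,E)$ one can find in polynomial time a set $U\subseteq V$ of \emph{terminals} such that:
\begin{itemize}
\item[(a)] every SCC of $G\setminus U$ has at most $|V|/2$ vertices;
\item[(b)] every $L\subseteq V$ with $|N^+(L)|\le k$ satisfies $|L\cap U|\le q$ or $|U\setminus L|\le q$.
\end{itemize}
\end{lemma}
\begin{proof}
Start with $U=V$, which satisfies (a). A \emph{cut} is a partition $(L,Z,M)$ of $V$ with $|Z|\le k$ and no edge from $L$ to $M$. It is \emph{improving} if both $L$ and $M$ contain more than $k$ terminals. Given an improving cut, let $X$ be the smaller of $L$ and $M$, and replace $U$ by $(U\setminus X)\cup Z$. This decreases $|U|$. It also preserves (a), because every new SCC either lies in $X$ or avoids the old terminals. So it suffices to find an improving cut whenever (b) fails.

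If (b) fails, some cut has more than $k2^k$ terminals in each of $L$ and $M$. Fix any $3k+1$ terminals. One of the two sides contains a set $Y$ of $k+1$ of them. We try all choices of $Y$, in both $G$ and its reverse, so we may assume $Y\subseteq M$. For the analysis, enlarge $L$ to a maximal set such that $Z=N^+(L)$ has size at most $k$ and $Y\cap(L\cup Z)=\emptyset$.

For $t\in L\cap U$, the set $Z_t=N^+(R_G(t,Z))\subseteq Z$ is a $t$--$Y$ separator. We claim that it is important. Let $Z^*$ be an important separator that dominates it, and let $X^*=R_G(t,Z^*)$. Then $Z_t\subseteq X^*\cup Z^*$, so $N^+(L\cup X^*)\subseteq(Z\setminus Z_t)\cup Z^*$. This set has size at most $k$ and avoids $Y$, as does $X^*$. The maximality of $L$ gives $X^*\subseteq L$. Hence $Z_t\subseteq Z^*$, and so $Z_t=Z^*$.

Since $Z$ has at most $2^k$ subsets, more than $k$ terminals $t$ share the same $Z_t$. Therefore, listing the important $t$--$Y$ separators of size at most $k$ for all $t$, we find one, $Z^*$, such that more than $k$ terminals cannot reach $Y$ in $G\setminus Z^*$. The vertices of $G\setminus Z^*$ that cannot reach $Y$, the set $Z^*$, and the remaining vertices form an improving cut.
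\end{proof}

\section{Single-source reachability in $G\setminus F$}
\label{sec:ssr}

Until the last theorem of this section, only vertices fail.

\subsection{Source families and solvers}

A \emph{generator} for a set $V$ is a digraph $\Gamma$ with a start vertex $\sigma$ and a \emph{budget} $\kappa$, where $V\subseteq V(\Gamma)\setminus\{\sigma\}$. A set $A\subseteq V$ is \emph{admissible} if $A=V\cap R_\Gamma(\sigma,\Phi)$ for some $\Phi\subseteq V(\Gamma)\setminus\{\sigma\}$ with $|\Phi|\le\kappa$.

An \emph{instance} is a digraph $G=(V,E)$ together with a generator for $V$. The edges of $\Gamma$ are unrelated to those of $G$. A \emph{scenario} is a pair $(A,F)$ with $A$ admissible, $F\subseteq V$ and $|F|\le k$. The vertices of $R_G(A,F)$ are \emph{live}, and the others are \emph{dead}.

Generators are used only during preprocessing. All our generators have $O(n)$ vertices and budget $O(1)$. This is because the recursion below has depth at most $k$, and each level adds $O(n)$ vertices and $O(1)$ to the budget.

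\begin{lemma}
\label{lem:derived}
Fix an instance, a set $V'$, and sets $B_1(y),B_2(y)\subseteq V$ for $y\in V'$. To each scenario $(A,F)$ associate the \emph{derived set}
\[
A'=\{y\in V' : B_1(y)\cap A\neq\emptyset \ \text{ or }\ B_2(y)\cap R_G(A,F)\neq\emptyset\}.
\]
There is a generator for $V'$, with budget $\kappa+k$, for which all derived sets are admissible. Moreover, one can compute in polynomial time subsets of $B_1(y)$ and $B_2(y)$ of size $O(1)$, the \emph{short lists} of $y$, that define the same $A'$ in every scenario.
\end{lemma}
\begin{proof}
Take disjoint copies of $\Gamma$, $G$ and $V'$. For $x\in V$, add an edge from the $\Gamma$-copy of $x$ to its $G$-copy. For $y\in V'$, add edges to $y$ from the $\Gamma$-copies of $B_1(y)$ and from the $G$-copies of $B_2(y)$. Delete the set $\Phi$ that defines $A$, and the $G$-copy of $F$. Then $\sigma$ reaches exactly the vertices $R_G(A,F)$ in $G$, and exactly $A'$ in $V'$. The short lists are given by Lemma~\ref{lem:rep}, with $r=0$, applied to the in-neighbors of $y$.
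\end{proof}

A \emph{$j$-solver} for an instance is a static data structure with two operations. An \emph{update} receives a scenario $(A,F)$ with $|F|\le j$, where $A$ is given by a membership procedure, and returns a \emph{state}. Updates do not alter the solver, so several states can coexist. A \emph{query} receives a state and a vertex, and tells whether the vertex is live. The \emph{cost} of an operation is its running time plus its number of membership calls.

Our queries have a special form. Each vertex has a record of $\Ot(1)$ named \emph{fields}. Each field holds an integer, which may be the number of a vertex. A procedure with input $v$ is \emph{local} if it makes $O(1)$ steps, each applied to $v$ or to a vertex read in an earlier step. A step does one of two things:
\begin{itemize}
\item it calls the membership procedure on that vertex; or
\item it reads a field of that vertex, and finds which of $\Ot(1)$ disjoint intervals, listed in the state, contains the value.
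\end{itemize}
The choice of the next step, and the final answer, depend only on the state and on the outcomes of the earlier calls and searches. A local procedure has cost $O(\log n)$. It stays local if its membership calls are replaced by local procedures.

\begin{proposition}
\label{prop:solver}
There is an absolute constant $c$ such that the following holds, with $\lambda_j=\log^{cj}n$. For $0\le j\le k$, every instance has a $j$-solver of size $O(|V|\lambda_j)$, with update cost $O(\lambda_j)$ and local queries. It can be built in polynomial time.
\end{proposition}

Let $\anc(v)$ be the set of vertices that reach $v$ in $G$, including $v$. For $j=0$, a vertex $v$ is live if and only if $\anc(v)$ meets $A$, so it suffices to store the short list for $B_1(v)=\anc(v)$. We now fix $j\geq1$ and assume the proposition for all smaller values. The exponents written $O(\cdot)$ below do not depend on $c$.

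\subsection{Failures that are spread out}

A \emph{split} of $G$ is a partition $(U,P_1,P_2,P_3)$ of $V$ with three properties: $U$ is given by Lemma~\ref{lem:terminals}, each $|P_a|\le|V|/2$, and there is no edge from $P_b$ to $P_a$ for $a<b$. To obtain one, sort the SCCs of $G\setminus U$ topologically. Let $P_1$ be the longest prefix with at most $|V|/2$ vertices, let $P_2$ be the next SCC (if any), and let $P_3$ be the rest.

We call $F$ \emph{spread} if $|F|\le j$ and $|F\cap P_a|\le j-1$ for $a=1,2,3$. Let $G^\circ$ be $G$ without the edges whose tail is a terminal.

\begin{lemma}
\label{lem:direct}
For any generator for $V$ there is a structure of size $O(|V|\lambda_{j-1})$ that, given a scenario $(A,F)$ with $F$ spread and a vertex $v$, tests whether $v\in R_{G^\circ}(A,F)$ at cost $O(\lambda_{j-1}\log n)$.
\end{lemma}
\begin{proof}
Let $A_a$ be the set of $y\in P_a$ that lie in $A$ or have an in-neighbor in $R_{G^\circ}(A,F)\cap\bigcup_{b<a}P_b$. In $G^\circ$, edges enter $P_a$ only from earlier parts. Hence
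\[
R_{G^\circ}(A,F)\cap P_a=R_{G[P_a]}(A_a,F\cap P_a).
\]
The set $A_a$ is derived, in the sense of Lemma~\ref{lem:derived}, from the instance on $G^\circ$. We store a $(j-1)$-solver for $G[P_a]$ with the resulting generator, and update these solvers in the order $a=1,2,3$. By the short lists, a membership call for $A_a$ takes one call for $A$ and $O(1)$ queries to the earlier solvers. Finally, a terminal lies in $R_{G^\circ}(A,F)$ if and only if it has not failed and it either lies in $A$ or has a non-terminal in-neighbor in $R_{G^\circ}(A,F)$. This too is tested with short lists.
\end{proof}

\begin{lemma}
\label{lem:spread}
There is a structure of size $O(|V|\lambda_{j-1})$ that, given a scenario $(A,F)$ with $F$ spread and a vertex $v$, tests whether $v$ is live at cost $O(\lambda_{j-1}\log^2n)$.
\end{lemma}
\begin{proof}
Assume $v\notin F$. Write $\langle B\rangle=R_{G^\circ}(B,F)$, and let $\out(W)$ be the set of heads of the edges of $G$ with tail in $W$. For $W\subseteq U\setminus F$, the set $\langle\out(W)\rangle$ consists of the vertices that $W$ reaches in $G\setminus F$ by at least one edge and with no terminal in between. We run two searches. Each of them either decides the query or finds $q+1$ terminals.

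\smallskip\noindent\emph{Forward search.}
Apply Lemma~\ref{lem:rep}, with $r=q$, to the terminals of $G^\circ$ in the graph constructed in the proof of Lemma~\ref{lem:derived}. This gives a list $\rho_0$ of $O(1)$ terminals with the following property in every scenario: if $|Z|\le q$ and $\langle A\rangle$ meets $U\setminus Z$, then $\langle A\rangle$ meets $\rho_0\setminus Z$. For a terminal $z$, the fixed set $\out(z)$ has a generator of budget $0$, and we get a list $\rho(z)$ with the same property for $\langle\out(z)\rangle$. Let $U_1=\rho_0$ and $U_{i+1}=U_i\cup\bigcup_{z\in U_i}\rho(z)$, so that $|U_q|=O(1)$. We store the structure of Lemma~\ref{lem:direct} for the given generator. For each $z\in U_q$ we store the set $\out(z)$, the list $\rho(z)$, and the structure of Lemma~\ref{lem:direct} for $\out(z)$.

Start with $Z=\emptyset$. While $|Z|\le q$, add to $Z$ a new terminal from $\rho_0\cap\langle A\rangle$, or from $\rho(z)\cap\langle\out(z)\rangle$ for some $z\in Z$. The $i$-th terminal added is live and belongs to $U_i$, so the required structures exist. Suppose that no terminal can be added. Then all terminals of
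\[
\Lambda=\langle A\rangle\cup\bigcup_{z\in Z}\langle\out(z)\rangle
\]
lie in $Z$. So $\Lambda$ contains $A\setminus F$ and no edge of $G\setminus F$ leaves it. Thus $\Lambda$ is the set of live vertices, and we test whether $v\in\Lambda$. Otherwise we have found $q+1$ live terminals, and we go on to the second search.

\smallskip\noindent\emph{Backward search.}
Number the terminals $t_1,t_2,\dots$. Consider the sets $\out(W)$, where $W$ is a prefix of this sequence with at most $q+k$ elements removed. They are admissible for the following generator of budget $q+k+1$. Take a path $\sigma,p_1,p_2,\dots$, an edge from each $p_i$ to a new vertex $t_i'$, and edges from $t_i'$ to $\out(t_i)$. We store the structure of Lemma~\ref{lem:direct} for this generator. To test $y\in\out(W)$, it suffices to inspect the first $q+k+1$ terminal in-neighbors of $y$, which we store.

Start again with $Z=\emptyset$. We maintain that every terminal in $Z$ reaches $v$ in $G\setminus F$. While $|Z|\le q$, let $W=U\setminus(Z\cup F)$ and test whether $\langle\out(W)\rangle$ meets $Z\cup\{v\}$. If it does, find by binary search the least $i$ such that $\langle\out(W\cap\{t_1,\dots,t_i\})\rangle$ meets $Z\cup\{v\}$. Then $t_i\in W$ reaches $v$, and we add it to $Z$.

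Suppose that the test fails. Then every terminal that reaches $v$ in $G\setminus F$ lies in $Z\cup\{v\}$. Indeed, otherwise the last terminal outside $Z\cup\{v\}$ on such a path would make the test succeed. Now consider, on any path from $A$ to $v$ in $G\setminus F$, the first vertex that is a terminal or is $v$. It lies in $\langle A\rangle\cap(Z\cup\{v\})$. So $v$ is live if and only if $\langle A\rangle$ meets $Z\cup\{v\}$, which we test.

\smallskip
In the remaining case, more than $q$ terminals are live and more than $q$ terminals reach $v$ in $G\setminus F$. The set $L$ of live vertices has $N^+(L)\subseteq F$. By Lemma~\ref{lem:terminals}(b), at most $q$ terminals are dead. Hence a live terminal reaches $v$, and $v$ is live.

In total we store $O(1)$ structures of Lemma~\ref{lem:direct}, and we use them $O(\log n)$ times.
\end{proof}

\subsection{Anchors}

Every nonempty $F$ is spread in some node of a recursive decomposition of $V$. We cannot afford to store, for every vertex and every node, how the vertex depends on that node. We can afford it when the vertex is tied to a member of the node.

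\begin{lemma}
\label{lem:anchor}
Suppose that each $f\in V$ is assigned $O(\log^2n)$ vertices, its \emph{anchors}. There is a structure of size $O(|V|\lambda_{j-1}\log^3n)$ that, given a scenario $(A,F)$ with $|F|\le j$ and an anchor $w$ of some $f\in F$, tests whether $w$ is live at cost $O(\lambda_{j-1}\log^2n)$.
\end{lemma}
\begin{proof}
For $S\subseteq V$, let $G_S$ be the digraph on $S$ that has an edge $(x,y)$ whenever $G$ has a path from $x$ to $y$ with no internal vertex in $S$. Build a tree of subsets of $V$. Its root is $V$, and the children of $S$ are the nonempty parts $P_1,P_2,P_3$ of a split of $G_S$. Every vertex belongs to $O(\log n)$ nodes.

For a node $S$, let $A_S$ be the set of $y\in S$ that can be reached from $A$ by a path, possibly trivial, whose only vertex in $S$ is $y$. This is a derived set, with $B_2(y)=\emptyset$. If $F\subseteq S$, then $R_G(A,F)\cap S=R_{G_S}(A_S,F)$. We store the short lists for $A_S$, and the structure of Lemma~\ref{lem:spread} for $G_S$ with the derived generator.

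Next let $w\notin S$ be an anchor of a vertex of $S$. Let $B_1$ be the set of vertices that reach $w$ in $G\setminus S$. Let $B_2$ be the set of $x\in S$ that have a path to $w$ whose only vertex in $S$ is $x$. If $F\subseteq S$, then $w$ is live if and only if $B_1$ meets $A$ or $B_2$ contains a live vertex. We store the short lists for this pair $(w,S)$. There are $O(|V|\log^3n)$ such pairs.

Given $F$ and $w$, let $S$ be the deepest node that contains $F$. No child of $S$ contains $F$, so $F$ is spread in $G_S$. Thus Lemma~\ref{lem:spread} tests any vertex of $S$. If $w\notin S$, its short lists reduce the test of $w$ to $O(1)$ such tests and $O(1)$ membership calls.
\end{proof}

\subsection{Regions and their dfs trees}

With a single source, one spanning tree would certify reachability in the absence of failures. The next lemma provides a small collection of trees that does this for all admissible sets.

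\begin{lemma}
\label{lem:regions}
One can compute in polynomial time lists $\roots(v)\subseteq\anc(v)$ of size $O(\log n)$ such that the following holds for the \emph{regions} $V_u=\{v:u\in\roots(v)\}$.
\begin{itemize}
\item[(a)] If an admissible set meets $\anc(v)$, then it meets $\roots(v)$.
\item[(b)] If $u$ reaches $w$, and $w$ reaches a vertex of $V_u$, then $w\in V_u$.
\end{itemize}
\end{lemma}
\begin{proof}
Given a linear order on $V$, put $u$ in $\roots(v)$ if $u$ is the first element of $A\cap\anc(v)$ for some admissible $A$. Then (a) is immediate. For (b), let $w$ reach $v\in V_u$. Since $u\in\anc(w)\subseteq\anc(v)$, the set $A$ that witnesses $u\in\roots(v)$ also witnesses $u\in\roots(w)$.

It remains to choose the order. Call $u$ \emph{essential} in a set $W$ if $A\cap W=\{u\}$ for some admissible $A$. By Lemma~\ref{lem:rep}, every $W$ has at most $b=2^\kappa$ essential elements. To test whether $u\in W$ is essential, add to $\Gamma$ a sink $\tau$ with edges from $W\setminus\{u\}$. We need a $\sigma$--$\tau$ separator of size at most $\kappa$ that leaves $u$ reachable, and by domination it is enough to try the important ones.

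We fill the positions from last to first. Let $W_i$ be the set of the $i$ vertices not yet placed. If $u\in W_i$ is put in position $i$, then $u\in\roots(v)$ exactly when $u$ is essential in $W_i\cap\anc(v)$. Give each $v$ the weight $2^e$, where $e$ is the number of elements assigned to $\roots(v)$ so far. By averaging, some $u\in W_i$ is essential in $W_i\cap\anc(v)$ only for a set of vertices $v$ that carries at most a $b/i$ fraction of the total weight. We put this $u$ in position $i$. The final total weight is at most $|V|\prod_{i\le|V|}(1+b/i)\le|V|\exp(b(1+\ln|V|))$. Hence $|\roots(v)|=O(b\log n)$ for all $v$.
\end{proof}

By (b), a nonempty region $V_u$ contains $u$ and every path between two of its vertices. In particular, $u$ reaches all of $V_u$ inside $V_u$. Let $T_u$ be a dfs tree of $G[V_u]$ rooted at $u$, and decompose it into heavy paths. For a heavy path $H$ of $T_u$ with top vertex $h$, let $Y_H=T_u(h)$. Each vertex lies on $O(\log n)$ heavy paths in total, and in $O(\log^2n)$ sets $Y_H$.

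\begin{lemma}
\label{lem:outside}
Let $H$ be a heavy path of $T_u$ with top vertex $h$. Suppose that $u\in A$ and that no proper ancestor of $h$ in $T_u$ has failed. If $x\notin Y_H$ has an edge into $Y_H$, then $x\in R_G(A,F)$ if and only if $x\in R_G(A,F\setminus Y_H)$.
\end{lemma}
\begin{proof}
One direction is trivial. For the other, let $P$ be a path from $A$ to $x$ that avoids $F\setminus Y_H$. If $P$ avoids $Y_H$, we are done. Otherwise let $y$ be its last vertex in $Y_H$, and let $P'$ be the part of $P$ from $y$ to $x$. Since $x$ has an edge into $Y_H$, Lemma~\ref{lem:regions}(b) shows that $P'$ lies in $V_u$.

We claim that $P'$ contains a proper ancestor of $h$. If $\pre(x)<\pre(h)$, then the edge from $x$ into $Y_H$ makes $x$ itself such an ancestor, by Lemma~\ref{lem:path}. Otherwise $x$ follows all of $Y_H$ in preorder. By Lemma~\ref{lem:path}, $P'$ then contains a common ancestor of $y$ and $x$, and this is a proper ancestor of $h$ because $x\notin Y_H$.

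This ancestor is live, by its tree path from $u$. The rest of $P'$ avoids both $Y_H$ and $F\setminus Y_H$, so $x$ is live.
\end{proof}

\subsection{Removing the failures of a heavy path}

Let $H=(h_0,\dots,h_{|H|-1})$ be a heavy path, listed from the top. A \emph{block} of $H$ is a nonempty set
\[
J(\ell,e)=\{h_p:\lfloor p/2^\ell\rfloor=e\},\qquad 0\le\ell\le\lceil\log|H|\rceil .
\]
The blocks form a binary tree of depth $O(\log n)$. We take as anchors of $f$ the first and last vertices of the children of all blocks that contain $f$, over all heavy paths through $f$. This gives $O(\log^2n)$ anchors.

Suppose that $H$ contains $i\geq1$ failures. The blocks that avoid $F$, but whose parent does not, partition $H\setminus F$. We call them the \emph{pieces} of $H$. There are $O(\log n)$ pieces, and their ends are anchors of failed vertices. On a subpath of $H$ without failures, the live vertices form a suffix. Call a piece \emph{mixed} if its first vertex is dead and its last vertex is live. Then at most $i+1$ pieces are mixed. Every other piece is entirely live or entirely dead, and its two ends tell us which.

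\begin{lemma}
\label{lem:mask}
For every heavy path $H$ and $1\le i\le j$ there is a family of $O(\log^{O(i)}n)$ subsets of $H$, the \emph{$i$-masks}, with the following property. In every scenario with $|F\cap H|=i$, some $i$-mask contains $F\cap H$ and avoids all mixed pieces. Given the mixed pieces, it can be identified in $O(\log^{O(1)}n)$ time.
\end{lemma}
\begin{proof}
Let $J(\ell_a,e_a)$, $1\le a\le r\le i+1$, be the mixed pieces. The at most $i(i+1)$ integers $\lfloor p/2^{\ell_a}\rfloor-e_a$, for $h_p\in F$, are nonzero and smaller than $|H|$ in absolute value. Together they have $O(\log n)$ prime divisors. So one of the first $O(\log n)$ primes, say $\pi=O(\log^2n)$, divides none of them. The set
\[
D=\{h_p:\lfloor p/2^{\ell_a}\rfloor\not\equiv e_a \pmod \pi\ \text{ for all } a\}
\]
contains $F\cap H$ and avoids the mixed pieces. It is determined by $\pi$ and by at most $i+1$ pairs $(\ell_a,\,e_a\bmod\pi)$. We take all sets of this form as $i$-masks.
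\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solver}]
\emph{The data structure.} We store:
\begin{enumerate}
\item For each $v$, the list $\roots(v)$, its short list (Lemma~\ref{lem:derived} with $B_1(v)=\roots(v)$), and the position of $v$ in each tree $T_u$ that contains it: preorder interval, heavy path, and index on that path.
\item The structure of Lemma~\ref{lem:anchor} for the anchors defined above.
\item A $(j-1)$-solver for the same instance, called the \emph{outer} solver.
\item For each heavy path $H$, each $1\le i\le j$ and each $i$-mask $D$, an \emph{inner} $(j-i)$-solver for $G[Y']$, where $Y'=Y_H\setminus D$. Its generator is that of the derived set
\[
A'=\{y\in Y': y\in A\ \text{ or $y$ has a live in-neighbor outside } Y'\}.
\]
We keep the short lists for $A'$. With every vertex of $Y_H$ and every entry of these lists, we record whether it lies in $D$ and, if so, its index on $H$.
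\end{enumerate}
Considering the last time a path enters $Y'$, we have
\begin{equation}
\label{eq:inner}
R_G(A,F)\cap Y'=R_{G[Y']}(A',F\cap Y').
\end{equation}

\smallskip\noindent\emph{Update.}
From the lists $\roots(f)$, $f\in F$, make a table of the $O(\log n)$ vertices $u\in A$ whose region meets $F$. For each such $u$, find the failures $f\in V_u$ that have no failed proper ancestor in $T_u$. Their subtrees are disjoint preorder intervals, which we also put in a table. For each of these pairs $(u,f)$, let $H$ be the heavy path of $T_u$ through $f$, let $i=|F\cap H|$, and do the following.
\begin{itemize}
\item[(i)] Test both ends of every piece of $H$ by Lemma~\ref{lem:anchor}, and choose an $i$-mask $D$ by Lemma~\ref{lem:mask}. Each vertex of $D$ has failed or lies in a piece that is not mixed. So we can now tell whether it is live by locating its index in a table of $O(\log n)$ intervals.
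\item[(ii)] Update the outer solver with $(A,F\setminus Y_H)$. This is allowed because $f\in Y_H$. By Lemma~\ref{lem:outside}, the resulting state tells, for any vertex outside $Y_H$ with an edge into $Y_H$, whether it is live in the scenario $(A,F)$.
\item[(iii)] Update the inner solver of $(H,i,D)$ with $(A',F\cap Y')$. This is allowed because $F\cap H\subseteq D$, so $|F\cap Y'|\le j-i$. An in-neighbor of $Y'$ that is outside $Y'$ lies either in $D$ or outside $Y_H$. So (i), (ii) and the short lists give a local membership procedure for $A'$.
\end{itemize}
The state consists of all these tables and states.

\smallskip\noindent\emph{Query.}
Given $v$, look for a vertex $u\in A$ in the short list of $\roots(v)$. If there is none, then $v$ is dead by Lemma~\ref{lem:regions}(a). Otherwise $v\in V_u$. Look up $u$ in the first table, and then the preorder number of $v$ in the table of $u$. If either search finds nothing, the tree path from $u$ to $v$ has no failure, and $v$ is live. Otherwise we obtain a pair $(u,f)$ that was handled by the update, with $v\in T_u(f)\subseteq Y_H$. If $v\in D$, we answer from the table in (i). If $v\notin D$, we query the inner solver, which is correct by~\eqref{eq:inner}.

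This procedure is local. It makes $O(1)$ reads, searches and membership calls, and at most one local query to an inner solver, whose own membership calls are answered by a local procedure.

\smallskip\noindent\emph{Bounds.}
Each vertex lies in $O(\log^2n)$ sets $Y_H$. So the size per vertex is
\[
O\Big(\lambda_{j-1}\log^3n+\sum_{i=1}^{j}\lambda_{j-i}\log^{O(i)}n\Big).
\]
The same count shows that each vertex has $\Ot(1)$ fields that are read by queries. An update handles $O(\log n)$ pairs $(u,f)$, each at cost $O(\lambda_{j-1}\log^{O(1)}n)$. Both bounds are $O(\lambda_j)$ if $c$ is a large enough absolute constant. The whole recursion creates $\Ot(n)$ nonempty solvers, and each needs polynomial time apart from its recursive calls.
\end{proof}

\begin{theorem}
\label{thm:ssr}
Let $k$ be fixed, and let $G$ be a digraph with $n$ vertices and a source $s$. One can build in polynomial time a deterministic data structure of size $O(n\log^{O(k)}n)$ with the following property. Any set $F$ of at most $k$ vertices and edges can be processed in $O(\log^{O(k)}n)$ time, after which a local procedure tests in $O(\log n)$ time whether $s$ reaches a given vertex in $G\setminus F$.
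\end{theorem}
\begin{proof}
Replace $G$ by the subgraph of Theorem~\ref{thm:bcr}, which has $O(n)$ edges, and subdivide each of them. A failed edge is translated into its subdividing vertex, or ignored if it was not kept. This takes $O(1)$ time, as in-degrees are bounded. Apply Proposition~\ref{prop:solver} with $j=k$ and the generator that has the single edge $(\sigma,s)$ and budget $0$. Then $A=\{s\}$, and a membership call is one comparison.
\end{proof}

\section{Pairwise strong connectivity queries}
\label{sec:pair}

From now on $F$ is a set of at most $k$ vertices and edges. We cover the possible SCCs by sets of small total size, each with a designated source.

Define a forest of \emph{clusters}. Its roots are the SCCs of $G$. A cluster $C$ has a terminal set $U_C$, given by Lemma~\ref{lem:terminals} for $G[C]$, and its children are the SCCs of $G[C]\setminus U_C$. Each $U_C$ is nonempty. Each vertex lies in $O(\log n)$ clusters and is a terminal of exactly one.

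In each cluster $C$, choose $\min\{2q+1,|U_C|\}$ terminals as \emph{pivots}. For $x\in C$, apply Lemma~\ref{lem:rep} with $\sigma=x$, $W=U_C$, $\kappa=k$ and $r=q$, once in $G[C]$ and once in its reverse. Let $Q_C(x)$ be the union of the two lists, so $|Q_C(x)|=O(1)$. If $x$ reaches at most $q$ terminals of $C$ in $G[C]\setminus F$, then each of them lies in $Q_C(x)$: take $Z$ to be the set of the others. The same holds for the terminals that reach $x$, if there are at most $q$ of them.

The \emph{zone} of a terminal $t\in U_C$ is
\[
W_t=\begin{cases} C & \text{if $t$ is a pivot,}\\ \{t\}\cup\{x\in C: t\in Q_C(x)\} & \text{otherwise.}\end{cases}
\]
Every vertex lies in $O(\log n)$ zones. Let $X_t$ be the SCC of $t$ in $G[W_t]\setminus F$, with $X_t=\emptyset$ if $t\in F$.

\begin{lemma}
\label{lem:cover}
Let $C$ be a cluster.
\begin{itemize}
\item[(a)] If $|U_C|>2q+1$, then for some pivot $t$ the set $X_t$ contains all but at most $2q$ vertices of $U_C$.
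\item[(b)] Let $X$ be an SCC of $G[C]\setminus F$ that meets $U_C$. If $X$ contains a pivot $t$ of $C$, then $X=X_t$. If it contains none, then $X=X_t$ for every $t\in X\cap U_C$.
\end{itemize}
\end{lemma}
\begin{proof}
The claim about pivots in (b) holds because their zone is $C$. If $|U_C|\le2q+1$, all terminals are pivots and nothing else is to be proved. Otherwise more than $q$ terminals survive. Order the SCCs of $G[C]\setminus F$ so that no edge leads from an earlier one to a later one. The union $L$ of any prefix has $|N^+(L)|\le k$ in $G[C]$, since each vertex of $N^+(L)$ has failed or is the head of a failed edge.

Let $X^*$ be the SCC at which the prefix first contains more than $q$ terminals. At most $q$ terminals lie in earlier SCCs. By Lemma~\ref{lem:terminals}(b), at most $q$ terminals lie outside this prefix. So $X^*$ misses at most $2q$ terminals and contains a pivot, which proves (a).

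Now let $X$ contain a terminal $t$ but no pivot, so that $X\neq X^*$. If $X$ precedes $X^*$, each $x\in X$ reaches at most $q$ terminals. If $X$ follows $X^*$, each $x\in X$ is reached by at most $q$ terminals. In both cases $t$ is one of them, so $t\in Q_C(x)$. Hence $X\subseteq W_t\subseteq C$, and $X=X_t$.
\end{proof}

\begin{theorem}
\label{thm:pair}
Let $k$ be fixed. For any digraph $G$ with $n$ vertices, one can build in polynomial time a deterministic data structure of size $O(n\log^{O(k)}n)$ that, given vertices $x,y$ and a set $F$ of at most $k$ vertices and edges, tests in $O(\log^{O(k)}n)$ time whether $x$ and $y$ are strongly connected in $G\setminus F$.
\end{theorem}
\begin{proof}
Let $X$ be an SCC of $G\setminus F$, and let $C$ be the smallest cluster that contains it. Then $X$ meets $U_C$, since otherwise it would lie in a child of $C$. By Lemma~\ref{lem:cover}(b), $X=X_t$ for some $t$. Conversely, each nonempty $X_t$ is strongly connected in $G\setminus F$. So $x$ and $y$ are strongly connected in $G\setminus F$ if and only if some $X_t$ contains both.

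For each $t$ we store the structure of Theorem~\ref{thm:ssr}, with source $t$, for $G[W_t]$ and for its reverse. Together they test membership in $X_t$. The zones have total size $O(n\log n)$, and a query examines the $O(\log n)$ zones that contain $x$.
\end{proof}

\begin{corollary}
\label{cor:two}
Under two vertex failures, pairwise strong connectivity queries can be answered in $O(n\log n)$ space and $O(\log n)$ time.
\end{corollary}
\begin{proof}
In each zone, use Choudhary's single-source oracle~\cite{Choudhary}, which handles two vertex failures in linear space and constant time. The zones that contain $x$, $y$ and the failures are matched by merging their sorted lists.
\end{proof}

\begin{corollary}
\label{cor:global}
For a set $F$ of at most $k$ edges, one can test deterministically whether $G\setminus F$ is strongly connected, in $O(n\log^{O(k)}n)$ space and $O(\log^{O(k)}n)$ time.
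\end{corollary}
\begin{proof}
This holds if and only if $G$ is strongly connected and the two ends of each failed edge are strongly connected in $G\setminus F$.
\end{proof}

\section{Counting the strongly connected components of $G\setminus F$}
\label{sec:count}

\subsection{Counting within a zone}

Fix a function $g$ on $\{1,\dots,n\}$ whose values are $O(\log n)$-bit integers, and store it as a table. Choose one terminal of each cluster as its \emph{leader}. Each vertex gets a field naming the cluster of which it is a terminal, and a marker field for each zone that contains it. The leader of $C$ also gets the weight $g(|C|)$, a field holding $|C|$, and a field naming the parent of $C$. Root clusters have the dummy parent $0$. A \emph{filter} requires $O(1)$ of these fields to exist and to lie in given intervals.

\begin{lemma}
\label{lem:range}
With $\Ot(n)$ additional space, given $F$, a terminal $t$ and a filter, we can compute in $\Ot(1)$ time the number and the total weight of the vertices that pass the filter in $X_t$, in $W_t\setminus X_t$, or in $V$. We can also list these vertices in $\Ot(1)$ time per vertex.
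\end{lemma}
\begin{proof}
Update the two structures of zone $W_t$ with $F$. Membership in $X_t$ is then decided by a local procedure with no membership calls, and the same holds after adding the filter. We let the procedure begin by reading the marker of $W_t$. (For $V$, only the filter is used.)

An \emph{attribute} is a sequence of field names of length $O(1)$. Its value at $v$ is obtained by reading these fields in turn, starting from $v$ and moving each time to the vertex just read. It is undefined if some field does not exist. Every record has $\Ot(1)$ fields, so only $\Ot(1)$ attributes are defined at any vertex.

For a fixed state, expand the procedure over all outcomes of its searches. This gives a decision tree of depth $d=O(1)$ and degree $\Ot(1)$, which has $\Ot(1)$ leaves. A vertex arrives at a given leaf if and only if at most $d$ specified attributes are defined at it and lie in specified intervals. Thus the set in question is a disjoint union of $\Ot(1)$ orthogonal ranges in dimension at most $d$.

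For each tuple of at most $d$ attributes, we store a range tree~\cite{Bentley} on the vertices at which they are all defined, provided there are any. Such a tree on $N$ points has size $O(N\log^dn)$. It returns counts and weight sums in $O(\log^dn)$ time, and it also reports points. Each vertex occurs in $\Ot(1)$ trees, so the total size is $\Ot(n)$.
\end{proof}

\subsection{Finding all component sizes}

A cluster $C$ is \emph{hit} if $G[C]$ contains a failed vertex or edge. There are $O(\log n)$ hit clusters, and the parent of a hit cluster is hit. A cluster is \emph{free} if it is not hit, and it is a root or its parent is hit. Free clusters are pairwise disjoint. An SCC of $G\setminus F$ is \emph{special} if it contains a terminal of a hit cluster.

\begin{lemma}
\label{lem:special}
Every special SCC of $G\setminus F$ is an SCC of $G[C]\setminus F$ that meets $U_C$, for some hit cluster $C$. The other SCCs of $G\setminus F$ are exactly the free clusters that are not contained in a special SCC.
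\end{lemma}
\begin{proof}
Let $X$ be an SCC of $G\setminus F$, and let $C$ be the smallest cluster that contains it, so that $X$ meets $U_C$. If $C$ is hit, then $X$ is special and has the stated form.

Suppose that $C$ is not hit. Then $C$ is strongly connected in $G\setminus F$, so $X=C$. If $C$ has a parent, the parent must be hit, since otherwise it too would be strongly connected. So $X$ is free. It is not special, because its vertices are terminals of $C$ or of descendants of $C$, and none of these clusters is hit.

Finally, any free cluster lies inside one SCC. If that SCC is not special, it is a free cluster, and so the two are equal.
\end{proof}

\begin{lemma}
\label{lem:findspecial}
In $\Ot(1)$ time we can find $O(\log n)$ terminals $t$, together with the sizes $|X_t|$, such that the sets $X_t$ are the special SCCs of $G\setminus F$, each listed once.
\end{lemma}
\begin{proof}
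For each hit cluster $C$, make all its pivots \emph{candidates}. If $|U_C|>2q+1$, use Lemma~\ref{lem:range} to find the pivot $t$ that maximizes $|X_t\cap U_C|$, and to list $U_C\setminus X_t$. By Lemma~\ref{lem:cover}(a) this set has at most $2q$ elements, and we make them candidates too. Discard the candidates that have failed.

An SCC of $G[C]\setminus F$ that contains no pivot of $C$ is disjoint from $X_t$, so all its vertices in $U_C$ are candidates. Therefore, by Lemmas~\ref{lem:cover}(b) and~\ref{lem:special}, every special SCC equals $X_{t'}$ for some candidate $t'$. Conversely, the set $X_{t'}$ of each candidate is contained in a special SCC.

Compute the sizes $|X_{t'}|$ by Lemma~\ref{lem:range}, and scan the candidates in order of nonincreasing size. Accept a candidate if it does not lie in the set of a previously accepted one. Among the candidates inside a given special SCC, the first one scanned has that whole SCC as its set. It is accepted, and all later ones are rejected.
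\end{proof}

\begin{theorem}
\label{thm:count}
Let $k$ and $g$ be fixed. For any digraph $G$ with $n$ vertices, one can build in polynomial time a deterministic data structure of size $\Ot(n)$ with the following property. Given a set $F$ of at most $k$ vertices and edges and an interval $I$, it returns in $\Ot(1)$ time the number of SCCs $X$ of $G\setminus F$ with $|X|\in I$, and the sum of $g(|X|)$ over these SCCs. In particular, it returns in $\Ot(1)$ time the number of SCCs of $G\setminus F$ and their largest and smallest size.
\end{theorem}
\begin{proof}
The special SCCs and their sizes are given by Lemma~\ref{lem:findspecial}. By Lemma~\ref{lem:special}, it remains to count the free clusters with size in $I$, and to subtract those that lie inside special SCCs.

Let $P$ range over the hit clusters and the dummy parent $0$. Use the filter that selects the leaders of the children of $P$ with size in $I$. Lemma~\ref{lem:range} counts these leaders in $V$, and in each special SCC $X_t$. From each count, remove the leaders of hit clusters; there are $O(\log n)$ of them and we test them one by one. What remains is the number of free children of $P$ with size in $I$, in total and inside each $X_t$. Here we use that a free cluster lies in $X_t$ exactly when its leader does. The special SCCs are disjoint, so subtraction gives the required number.

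The same computation with weights gives the sum of $g(|X|)$. The largest and smallest sizes follow by binary search on $I$.
\end{proof}

\subsection{A lower bound for two failures}

For one failure, the number of SCCs is available in constant time from $O(n)$ space~\cite{GIP}. We show that this does not extend to two. P\u{a}tra\c{s}cu~\cite{Patrascu} proved that orthogonal range counting for $N$ points on an $N\times N$ grid, with $N\log^{O(1)}N$ cells of $O(\log N)$ bits, requires $\Omega(\log N/\log\log N)$ cell probes per query. A range count is a signed sum of four dominance counts, so the bound also holds for dominance counting.

\begin{theorem}
\label{thm:lower}
Any data structure of size $n\operatorname{polylog}n$ that returns the number of SCCs of a strongly connected digraph after two edge failures, or after two vertex failures, has query time $\Omega(\log n/\log\log n)$ in the cell-probe model with $O(\log n)$-bit cells.
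\end{theorem}
\begin{proof}
Given the $N$ points, take two paths $s,a_1,\dots,a_N$ and $s,b_1,\dots,b_N$. For each point $(x,y)$, add a vertex with incoming edges from $a_x$ and $b_y$. Finally, add an edge to $s$ from every other vertex. This digraph is strongly connected and has $n=3N+1$ vertices.

Delete the edges that enter $a_i$ and $b_j$. The vertices that $s$ still reaches form one SCC. Every other vertex is an SCC by itself, since all cycles pass through $s$. So the number of SCCs is
\[
1+(N-i+1)+(N-j+1)+|\{\text{points }(x,y): x\geq i,\ y\geq j\}|.
\]
If we delete the vertices $a_i$ and $b_j$ instead, the number is smaller by two. In both cases one query yields a dominance count.
\end{proof}

\section{Conclusions}
\label{sec:concl}

For every fixed number of failures, near-linear space and polylogarithmic query time suffice for single-source reachability, for pairwise strong connectivity, and for the number and sizes of the SCCs. For counting, the query time is optimal up to the exponent of the logarithm.

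Several questions remain. First, our lower bound concerns counting only. Can pairwise queries be answered in $O(n)$ space and $O(1)$ time for some $k\geq2$? Such a structure could not rely on storing a subgraph that preserves all SCCs, since that may need $\Omega(n\log n)$ edges~\cite{LF}. Second, our preprocessing time is polynomial, whereas that of~\cite{GIP} is linear. Can it be made near-linear? Third, for one failure the structure of~\cite{GIP} also lists all the vertices or edges that separate two given vertices, in time proportional to their number. We have not extended this query to several failures. Finally, it would be useful to reduce the dependence on $k$, both in the hidden constants and in the exponent of Theorem~\ref{thm:count}.

\end{document}
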